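\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thrm]{Example}
\DeclareMathOperator{\nd}{nd}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Irred}{Irred}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}

\title{Kernels of Lefschetz operators beyond the lef range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the kernel of a product of arbitrary nef classes on the
$(1,1)$-cohomology of a compact K\"ahler manifold. It is generated by divisors,
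by differences of movable classes, and by tangent directions of the
pseudo-effective cone. This gives all equality cases of the Khovanskii-Teissier
inequality for transcendental nef classes. In bidegree $(l,l)$ we prove that the
same three families, taken on subvarieties, generate the kernel as soon as the
classes are lef below degree $l-1$. This is one step less than Hu requires for
semiample line bundles, and the remaining hypothesis cannot be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$ with a K\"ahler class
$\omega$, and let $\cL=(L_1,\dots,L_m)$, $m\ge1$, be a collection of nef classes,
with repetitions allowed. Cohomology has real coefficients, and top-degree
classes are identified with their integrals. For $I\subset[m]$ put
$L_I=\sum_{i\in I}L_i$ and $\cL_I=\prod_{i\in I}L_i$, and write $\cL$ also for
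$\cL_{[m]}$. Fix $l\geq1$ with $d=m+2l\le n$. If the $L_i$ are K\"ahler, then
\[
\cL:H^{l,l}(X)\to H^{d-l,d-l}(X)
\]
is injective \cite{DN,Cat}. For nef classes its kernel contains
\[
Z^l(\cL)=\Span_\R\{[V]:V\in\Irred^l(X),\ \cL\cdot[V]=0\},
\]
where $\Irred^l(X)$ is the set of irreducible subvarieties of codimension $l$.

De Cataldo-Migliorini \cite{dCM} showed that subvarieties are the only
obstructions to the hard Lefschetz theorem for a semiample line bundle. Mixed
and truncated versions are due to Hu-Shang-Xiao \cite{HSX}, Li-Zheng \cite{LZ}
and Hu \cite{Hu}. Put $\nd_V(L)=\max\{k:L^k\cdot[V]\ne0\}$ and $\nd=\nd_X$.
Following \cite{Hu}, we call $\cL$ \emph{$d$-lef below degree $r$} if
\[
\nd_V(L_I)\ge|I|+2l-2c\qquad
\text{for all }\emptyset\ne I\subset[m],\ c\le r-1,\ V\in\Irred^c(X).
\]

\begin{thrm}[{Hu \cite[Theorems 1.5 and 1.10]{Hu}}]\label{hu}
Let $X$ be projective and let $\cL$ be $d$-lef below degree $l$. If the $L_i$
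are semiample line bundles, or if $l=1$ and $m=n-2$, then
$\ker\cL\cap H^{l,l}(X)=Z^l(\cL)$.
\end{thrm}

For $l=1$ the hypothesis says that $\nd(L_I)\ge|I|+2$ for all $I$, that is,
$\cL$ is supercritical. For convex polytopes, Shenfeld-van Handel \cite{SvH}
found the kernel without this hypothesis, and a second family of
``degenerate'' elements appears. Hu-Xiao \cite[\S1.2]{HX} conjectured an analogue
for all nef collections on compact K\"ahler manifolds. In this paper we
determine the kernel in that generality, and then extend the answer to higher
degrees.

\subsection{Kernels in bidegree $(1,1)$}
We write $\alpha\le\beta$ if $\beta-\alpha$ is pseudo-effective. A class is
\emph{movable} (or modified nef) if it is a limit of pushforwards of K\"ahler
classes from modifications. To a nef class $L$ we attach two subspaces of
$H^{1,1}(X)$:
\begin{align*}
F(L)&=\Span_\R\{P\text{ movable}:P\le L\},\\
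T(L)&=\{x:\text{for every }\epsilon>0\text{ there is }C>0
\text{ with }\pm x\le CL+\epsilon\omega\}.
\end{align*}
Thus $T(L)$ is the largest subspace of the closed tangent cone to the
pseudo-effective cone at $L$. For $\emptyset\ne I\subset[m]$ define
\[
K_I(X)=\begin{cases}
0&\text{if }\nd(L_I)\ge|I|+2,\\
\{x\in F(L_I):x\cdot\cL_I\cdot\omega^{n-|I|-1}=0\}&\text{if }\nd(L_I)=|I|+1,\\
T(L_I)&\text{if }\nd(L_I)=|I|,\\
H^{1,1}(X)&\text{if }\nd(L_I)<|I|.
\end{cases}
\]

\begin{thrm}\label{main1}
For arbitrary nef classes $L_1,\dots,L_m$ with $m\le n-2$ on a compact K\"ahler
manifold,
\[
\ker\cL\cap H^{1,1}(X)=Z^1(\cL)+\sum_{\emptyset\ne I\subset[m]}K_I(X).
\]
\end{thrm}

\begin{cor}\label{KT}
Let $m=n-2$, and let $A,B$ be nef with $\cL AB>0$. Then
$(\cL AB)^2=(\cL A^2)(\cL B^2)$ if and only if
$A-cB\in Z^1(\cL)+\sum_IK_I(X)$ for some $c>0$.
\end{cor}

\begin{cor}\label{critical}
Let $m=n-2$, and let $\cL$ be critical, that is, $\nd(L_I)\ge|I|+1$ for all
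$I\ne\emptyset$.
\begin{enumerate}
\item $\ker\cL\cap H^{1,1}(X)$ is spanned by $Z^1(\cL)$ and the differences
$P-P'$ of movable classes with $\cL PP'=0$ and $\cL\omega P=\cL\omega P'$.
\item $\cL$ is injective on $H^{1,1}(X)$ if and only if it annihilates no prime
divisor and every $L_I$ with $\nd(L_I)=|I|+1$ spans an extremal ray of the
movable cone.
\end{enumerate}
\end{cor}

The conjecture of Hu-Xiao is statement (1) for all collections, except that
their pairs $(P,P')$ are nef on a modification and are then pushed forward. For
non-critical collections it fails, because it misses $T(L_I)$; see
Example \ref{tangentex}. For critical collections, Corollary \ref{critical}
proves it with movable pairs. We do not know whether these can always be
replaced by nef pairs on a modification.

\subsection{Kernels in higher degrees}
For every irreducible subvariety $V$ fix a K\"ahler resolution
$\iota_V:\widetilde V\to X$. We define $K_I(\widetilde V)$ using the pulled-back
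collection. Our main theorem contains Theorem \ref{main1} as the case $l=1$,
where its hypothesis is empty.

\begin{thrm}\label{main}
Let $\cL$ be a collection of nef classes on a compact K\"ahler manifold that is
$d$-lef below degree $l-1$. Then
\[
\ker\cL\cap H^{l,l}(X)=Z^l(\cL)+\sum_{V\in\Irred^{l-1}(X)}\
\sum_{\emptyset\ne I\subset[m]}\iota_{V*}K_I(\widetilde V).
\]
\end{thrm}

If $\cL$ is $d$-lef below degree $l$, then every $K_I(\widetilde V)$ is zero. So
Theorem \ref{hu} holds for all nef classes on compact K\"ahler manifolds. On the
other hand, Theorem \ref{main} fails if lefness is lowered by one more step
(Example \ref{sharp}).

\subsection{Approximation by movable classes}
The main difficulty is to produce movable classes below a nef class that comes
from no fibration. We obtain them from an estimate that is uniform in the
K\"ahler class. For a K\"ahler class $M$ put
\[
\deg_M(x)=\frac{M^{n-1}x}{M^n},\qquad
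\|x\|_M^2=2\deg_M(x)^2-\frac{M^{n-2}x^2}{M^n}.
\]

\begin{thrm}\label{approx}
For $n\ge3$ and $\epsilon>0$ there is $C=C(n,\epsilon)$ with the following
property. If $M$ is a K\"ahler class on a compact K\"ahler $n$-fold and
$\|x\|_M\le1$, then
\[
x=P-\lambda M+\beta_1-\beta_2,
\]
where $P$ is movable, $\beta_1,\beta_2$ are pseudo-effective,
$0\le\lambda\le C$, $\deg_MP\le C$ and $\deg_M(\beta_1+\beta_2)\le\epsilon$.
\end{thrm}

The proof uses the differentiability of the volume, due to Witt Nystr\"om
\cite{WN19} for projective manifolds and to Tosatti \cite{Tos} in general. It
also uses the Minkowski problem for curve classes, as in Lehmann-Xiao
\cite{LX}. Its inductive step is modelled on the local Alexandrov-Fenchel
inequality of \cite{SvH} and the local Hodge index inequality of \cite{HX}.

Section \ref{sec:dec} collects the tools and separates the subsets $I$.
Section \ref{sec:sub} moves the kernel to subvarieties. Theorem \ref{approx} is
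proved in Section \ref{sec:approx} and applied to a single class in
Section \ref{sec:single}. Section \ref{sec:app} finishes the proofs and gives
the examples.

\section{Positivity and decoupling}\label{sec:dec}

In this section we list the results we quote, and we decouple the kernel without
any lefness assumption. Modifications are compositions of smooth blow-ups,
divisors have real coefficients, and pullbacks are often left implicit.

\subsection{Positivity}
A product of nef classes, possibly multiplied by a subvariety, contains a closed
positive current. Hence it is zero as soon as its degree is zero. A product $q$
of $n-2$ nef classes defines a form $q(x,y)=qxy$ on $H^{1,1}(X)$. We have
$q(P,\beta)\ge0$ for $P$ movable and $\beta$ pseudo-effective, and
$q(D,D')\ge0$ for distinct prime divisors. By \cite[Proposition 4.17]{Hu},
\begin{equation}\label{kerq}
\ker(\cL_I\,\omega^{n-2-|I|})\cap H^{1,1}(X)=\ker\cL_I\cap H^{1,1}(X).
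\end{equation}

By the Hodge index theorem, $q$ has at most one positive eigenvalue. Suppose
$q(M,M)>0$. Then $q(x,x)q(M,M)\le q(x,M)^2$, and $q(x,M)=0\le q(x,x)$ forces
$x\in\ker q$. The form $\|x\|_q^2=2q(x,M)^2/q(M,M)-q(x,x)$ is positive
semidefinite, and
\begin{equation}\label{CS}
\begin{gathered}
|q(x,y)|\le\|x\|_q\|y\|_q,\qquad q(x,M)^2\le q(M,M)\|x\|_q^2,\\
\|z\|_q^2\le2q(z,M)^2/q(M,M)\quad\text{if }q(z,z)\ge0.
\end{gathered}
\end{equation}

We use the following facts.
\begin{itemize}
\item[(V1)] \cite{Bo02,Bo04} The volume is continuous, and it is positive
exactly on big classes. A pseudo-effective class is the sum of a movable class
of the same volume and an effective divisor. On some modification, a big class
is a K\"ahler class plus an effective simple normal crossing divisor. The
non-K\"ahler locus of a movable class plus a K\"ahler class contains no divisor.
\item[(V2)] \cite{Pop} If $P$ is movable and $M$ is K\"ahler, then
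$P\le n\deg_M(P)M$.
\item[(V3)] \cite{BDPP,WN19,Tos} The volume is $C^1$ on the big cone, with
differential $n\langle\alpha^{n-1}\rangle$ at $\alpha$. Resolving K\"ahler
currents with analytic singularities in $\alpha$ gives decompositions
$\pi^*\alpha=Q+[E]$ with $Q$ nef and $E$ effective. They form a directed set,
along which $Q^n\to\vol(\alpha)$ and
$\pi_*Q^{n-1}\to\langle\alpha^{n-1}\rangle$. In particular $Q^{n-1}E\to0$.
\item[(V4)] \cite[Theorem C]{WN24} Let $D$ be a smooth prime divisor that is not
in the non-K\"ahler locus of $\alpha$, with strict transform $\widetilde D$.
Along the same directed set, $Q^{n-1}\widetilde D$ tends to the restricted
volume, which equals $\langle\alpha^{n-1}\rangle D$.
\end{itemize}

\subsection{Weight filtrations}
Put $H(X)=\bigoplus_iH^{i,i}(X)$. The weight filtration $W=W(L)$ of a nef class
$L$, centered at $0$, satisfies $W_j=\sum_{c\ge0}L^c\ker L^{j+2c+1}$ for
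$j\ge0$. Every map commuting with $L$ preserves it. We give
$\Gr^i_w=\Gr^W_wH^{i,i}(X)$ the \emph{perversity} $2i+w-n$. The spaces $\Gr^i_w$
and $\Gr^{n-i}_{-w}$ are dual. The class $L$ induces
$\bar L:\Gr^i_w\to\Gr^{i+1}_{w-2}$, and any $(1,1)$-class $A$ induces
$\bar A:\Gr^i_w\to\Gr^{i+1}_w$.

We need three parts of the decomposition package of Amini-Huh-Larson
\cite[\S1]{AHL}. Let $A$ be K\"ahler.
\begin{itemize}
\item[(W1)] $\bar A^r$ maps perversity $-r$ isomorphically onto perversity $r$.
\item[(W2)] Let $0\ne y\in\Gr^i_w$ have perversity $-r$, with $w,r\ge0$. If
$\bar L^{w+1}y=\bar A^{r+1}y=0$, then $(-1)^iy^2L^wA^r>0$.
\item[(W3)] Let $L=L_I$ and $B=\R[L_i:i\in I]$. The filtration by perversity is
split by graded $B$-submodules. Each of them has a $B$-invariant pairing for
which $L$ satisfies hard Lefschetz and the Hodge-Riemann relations.
\end{itemize}

\subsection{Decoupling}
Put
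\[
U_I(X)=\ker\cL_I\cap W_{|I|-1}(L_I)\subset H(X).
\]
These graded subspaces are preserved by pullbacks and pushforwards. The use of
purity in the next proof comes from \cite{Hu,LZ}.

\begin{prop}\label{decouple}
For every nef collection,
$\ker\cL\cap H(X)=\sum_{\emptyset\ne I\subset[m]}U_I(X)$.
\end{prop}
\begin{proof}
The classes $\omega+\sum t_iL_i$ with $t_i\ge0$ are K\"ahler. So the $L_i$ are
the monodromy logarithms of a nilpotent orbit on $H(X)$; see \cite{Cat}.
Consider the partial Koszul complex with terms $\bigoplus_{|J|=p}\cL_JH(X)$. The
purity theorem \cite{CKS,KK} says that each of its cohomology classes of degree
$p$ has a representative with components in $\cL_JW_p(L_{[m]})$.

With suitable signs, the map $(\cL_{[m]\setminus r}v_r)_r\mapsto\sum v_r$
identifies the cohomology in degree $m-1$ with
$\ker\cL/\sum_r\ker\cL_{[m]\setminus r}$. Hence
\[
\ker\cL=\sum_r\ker\cL_{[m]\setminus r}+U_{[m]}(X),
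\]
and we conclude by induction on $m$.
\end{proof}

\section{Reduction to subvarieties}\label{sec:sub}

The goal of this section is the following statement.

\begin{prop}\label{support}
If $\nd(L_I)\ge|I|+2i$, then $U_I(X)\cap H^{i,i}(X)$ is contained in
$\sum_{V\subsetneq X}\iota_{V*}U_I(\widetilde V)$.
\end{prop}

\subsection{K\"ahler forms with bounded trace}
The next lemma concerns subsolutions of the $J$-equation. Their regularization
by Bergman kernels is due to Liu \cite{Liu}, and the gluing follows Demailly
\cite{Dem}. We prove the version that we need.

\begin{lem}\label{trace}
Let $M$ be a K\"ahler class, $\theta$ a K\"ahler form, and
$\tau>\tau_0=nM^{n-1}[\theta]/M^n$. There are a modification $\pi:Y\to X$, a
K\"ahler form $\Omega$ on $Y$, and an effective simple normal crossing divisor
$E$ such that $\pi^*M=[\Omega]+[E]$ and $\tr_\Omega\pi^*\theta<\tau$.
\end{lem}
\begin{proof}
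Fix $\tau_1\in(\tau_0,\tau)$ and a K\"ahler form $\Omega_0\in M$. The function
$\Omega\mapsto\tr_\Omega\theta$ is convex and decreasing.

\emph{Step 1.} We claim that there are K\"ahler forms $\Omega_j\in M$ with
$(\tr_{\Omega_j}\theta-\tau_1)_+\to0$ in $L^1$. Otherwise the Hahn-Banach
theorem gives a bounded probability density $g$ with
$\int g\tr_\Omega\theta>\tau_1$ for all K\"ahler forms $\Omega\in M$. Approximate
$g$ in $L^1$ by smooth positive probability densities $g_j$. By Yau's theorem
there is $\Omega_j'\in M$ with volume form proportional to $g_j$, and then
$\int g_j\tr_{\Omega_j'}\theta=\tau_0$. The trace of $\theta$ with respect to
$(1-\eta)\Omega_j'+\eta\Omega_0$ is at most
$\min(C/\eta,\tr_{\Omega_j'}\theta/(1-\eta))$. Its integral against $g$ is
therefore at most $\tau_0/(1-\eta)+o(1)$, a contradiction for small $\eta$.

Let $\Omega_0+\ddb\varphi$ be a weak limit of the $\Omega_j$. Cover $X$ by small
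coordinate balls $B_a$. Near $\overline{B_a}$ write $\Omega_0=\ddb h_a$, and
choose constant forms $\theta_a$ with $\theta_a\le\theta\le(1+\eta)\theta_a$. By
Jensen's inequality, every convolution $\psi$ of $h_a+\varphi$ satisfies
$\tr_{\ddb\psi}\theta_a\le\tau_1$.

\emph{Step 2.} Let $\mathcal B$ be the Bergman kernel of $B_a$ on the diagonal,
for the weight $e^{-k\psi}$. We show that $k^{-1}\log\mathcal B$ satisfies the
same trace bound. Take coordinates $z_j$ that are orthonormal for $\theta_a$ and
centered at a given point. Let $f$ be a unit vector orthogonal to the
holomorphic functions vanishing there. The squared norm of $dz_j$ for the metric
$\ddb\log\mathcal B$ at that point is
\[
\min\{\|g\|^2:g(0)=0,\ dg(0)=f(0)dz_j\}\le\|z_jf\|^2=\|\bar z_jf\|^2.
\]
The function $\bar z_jf$ is orthogonal to all holomorphic functions.
H\"ormander's estimate thus gives
$\|\bar z_jf\|^2\le k^{-1}\int\psi^{j\bar j}|f|^2e^{-k\psi}$. Summing over $j$
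proves the bound.

As $\psi$ decreases to $h_a+\varphi$, Montel's theorem shows that the kernels
converge, with all derivatives, to the kernel $\mathcal B_a$ of the limit
weight. Hence $k^{-1}\log\mathcal B_a$ satisfies the bound where
$\mathcal B_a\ne0$.

\emph{Step 3.} Put $u_a=k^{-1}\log\mathcal B_a-h_a$. By H\"ormander's estimate,
restricting to a smaller ball changes a Bergman kernel at interior points by a
bounded factor, independent of the plurisubharmonic weight. Since $h_a-h_b$ is
pluriharmonic, $|u_a-u_b|\le C/k$ on compact subsets of $B_a\cap B_b$.

Choose $B_a'\Subset B_a''\Subset B_a$ such that the $B_a'$ cover $X$. Choose
smooth $\chi_a\le0$ equal to $0$ on $B_a'$ and to $-1$ near $\partial B_a''$.
For $\kappa$ small and then $k$ large, the regularized maximum of the functions
$(u_a+\kappa\chi_a)|_{B_a''}$ is a global function $u$. By convexity, the trace
of $\theta$ with respect to $\Omega_0+\ddb u$ is at most some $\tau_2<\tau$
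outside the poles, if $\eta$ is small.

Let $\pi$ be a log resolution of the multiplier ideal of $k\varphi$. This ideal
is generated on $B_a$ by the functions that define $\mathcal B_a$. So the
$\pi^*u_a$ all have the same divisorial pole, with smooth remainders. Hence
$\pi^*(\Omega_0+\ddb u)$ is an effective divisor plus a smooth form
$\Omega'\ge\pi^*\theta/\tau$. There is a form $\chi$, representing minus an
effective exceptional divisor, such that $\Omega'+\chi$ is K\"ahler. Take
$\Omega=\Omega'+\eta'\chi\ge(1-\eta')\Omega'$ with $\eta'>0$ small.
\end{proof}

\subsection{Restriction in high perversity}
Let $L$ be nef, put $\delta=n-\nd(L)$, and let $\theta\in\omega$ be a K\"ahler
form. For $M=\omega+NL$, the number $\tau_0$ tends to $\delta$ as $N\to\infty$.
Fix $N$ large, and apply Lemma \ref{trace} with some $\tau<\delta+1$. Let $E_a$
be the components of $E$.

\begin{lem}\label{restrict}
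The restriction $\Gr H(Y)\to\bigoplus_a\Gr H(E_a)$ is injective in all
perversities greater than $\delta$.
\end{lem}
\begin{proof}
The kernel in these perversities is stable under $\bar\Omega$ and under the
$\mathfrak{sl}_2$ generated by $\bar L$. If it is nonzero, it contains a nonzero
$\bar L$-primitive element killed by $\bar\Omega$. By (W1) this element is
$\bar\Omega^ry$, where $r\ge\delta+1$ and $y\in\Gr^i_w$ is as in (W2). Thus
$h=(-1)^iy^2L^w\Omega^r>0$.

The restriction $y|_{E_a}$ has perversity $1-r$ and is killed by
$\bar\Omega^r$ and $\bar L^{w+1}$. By (W2) on $E_a$ we get
$(-1)^iy^2L^w\Omega^{r-1}E\ge0$. Since $\omega+NL=\Omega+E$ and
$\bar L^{w+1}y=0$, it follows that
\begin{equation}\label{lower}
(-1)^iy^2L^w\Omega^{r-1}\omega\ge h.
\end{equation}

Put $e=n-2i=w+r$. For a K\"ahler form $A$, a primitive real $(i,i)$-form $\zeta$
and a semipositive form $\vartheta$, we have pointwise
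\begin{equation}\label{pointwise}
(-1)^i\zeta^2\wedge A^{e-1}\wedge\vartheta\le
\frac{\tr_A\vartheta}{e}\,(-1)^i\zeta^2\wedge A^e.
\end{equation}
It suffices to check this for $\vartheta=\sqrt{-1}dz_n\wedge d\bar z_n$ in
orthonormal coordinates. On $\{dz_n=0\}$ we have $\zeta=\zeta_0+A\wedge\zeta_1$
with $\zeta_0,\zeta_1$ primitive, and $\zeta_1$ contributes negatively. So the
left side is at most $(e-1)!\,|\zeta|^2dV$, which is the right side.

For $s>0$, the class $A_s=\Omega+L/s$ contains K\"ahler forms dominating
$(1-\eta)\Omega$ for any $\eta>0$. Applying \eqref{pointwise} to harmonic forms
gives
\begin{equation}\label{prim}
(-1)^iz^2A_s^{e-1}\omega\le\frac\tau e\,(-1)^iz^2A_s^e
\qquad\text{for all }z\in\ker A_s^{e+1}\cap H^{i,i}(Y).
\end{equation}
Choose a graded splitting of $W$, and conjugate by the map that is $s^{-j/2}$ in
weight $j$. As $s\to0$, the operators $A_s,\omega$ and the Poincar\'e pairing
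converge to $\bar\Omega+\bar L,\bar\omega$ and the graded pairing. By (W1),
$\bar\Omega+\bar L$ satisfies hard Lefschetz, so the primitive subspaces
converge too. Hence \eqref{prim} holds in the limit for $y$, where it reads
\[
\binom{e-1}{w}(-1)^iy^2L^w\Omega^{r-1}\omega\le\frac\tau e\binom ew h.
\]
So the left side of \eqref{lower} is at most $\tau h/r<h$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{support}]
Take $L=L_I$. Let $\phi:H'=\bigoplus_aH(E_a)\to H(X)$ be the pushforward, and
shift the degrees of $H'$ so that $\phi$ preserves degree. Let $\mathcal P$
denote the filtrations by perversity, normalized on $H'$ by the same formula as
on $H(X)$. Since $\pi_*\pi^*=\mathrm{id}$, the dual of Lemma \ref{restrict} says
that $\Gr_p^{\mathcal P}\phi$ is surjective for $p<-\delta$.

The kernel of $\Gr_p^{\mathcal P}\phi$ is generated under $L$ by primitive
vectors. By (W3) it is nondegenerate, so its orthogonal complement is a
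$B$-stable complement. Hence $\Gr_p^{\mathcal P}\phi$ is also surjective on the
kernels of $\cL_I$. By (W3) again, these kernels lift to $H'$. Induction on $p$
gives
\[
\ker\cL_I\cap\mathcal P_pH(X)=\phi(\ker\cL_I\cap\mathcal P_pH')
\qquad(p<-\delta).
\]
By assumption we may take $p=2i+|I|-1-n$. Thus $U_I(X)\cap H^{i,i}(X)$ lies in
the sum of the pushforwards of the $U_I(E_a)$. Finally, put $V=\pi(E_a)$. A
modification of $E_a$ maps to $\widetilde V$, so the pushforward of $U_I(E_a)$
lies in $\iota_{V*}U_I(\widetilde V)$.
\end{proof}

\section{Approximation by movable classes}\label{sec:approx}

In this section we prove Theorem \ref{approx}. The first step shows that a bound
on the Hodge norm for $M$ gives bounds for mixed products of $M$ and a smaller
nef class, after a small correction by divisors.

\begin{lem}\label{truncate}
Let $M,Q,A$ be nef classes on a compact K\"ahler manifold of dimension $n\ge3$.
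Let the $G_j$ be finitely many positive multiples of distinct prime divisors.
Assume that
\[
2nM=Q+A+\sum G_j,\qquad a_b:=M^{n-b}Q^b\in(\tfrac12,2)\quad(0\le b\le n).
\]
For $0\le b\le n-2$ put $S_b=M^{n-2-b}Q^b$ and $\|\cdot\|_b=\|\cdot\|_{S_b}$, with
reference class $M$. Suppose that $\|x\|_0<2$ and that $RA\pm x$ are nef for
some $R\ge1$. Then for every $\sigma>0$ there are real numbers $u_j$ with
\[
|u_j|\le2^nR,\qquad\sum|u_j|M^{n-1}G_j\le\sigma,\qquad
\max_b\Big\|x+\sum u_jG_j\Big\|_b\le C(n,\sigma).
\]
\end{lem}
\begin{proof}
Add a small K\"ahler class to $M$ and to $Q$, and $2n-1$ times it to $A$. The
hypotheses persist, and the conclusion passes to the limit because the $u_j$ are
bounded. So we may assume that $M,Q,A$ are K\"ahler. Put
\[
q_k=M^{n-2-k}(M+Q)^k=\sum_b\binom kbS_b,\qquad c_b(y)=\frac{S_bMy}{a_b},
\]
\[
\mathcal E_k(y)=\sum_b\binom kb\|y\|_b^2
=2\sum_b\binom kba_bc_b(y)^2-q_k(y,y).
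\]
By Cauchy-Schwarz, $\|y\|_{q_k}^2\le\mathcal E_k(y)$. For $0\le k\le n-2$ we
construct $x_k=x+\sum u_j^{(k)}G_j$ with
\[
|u_j^{(k)}|\le2^kR,\qquad\sum|u_j^{(k)}|M^{n-1}G_j\le k\sigma/n,\qquad
\mathcal E_k(x_k)\le C_k(n,\sigma).
\]
The case $k=n-2$ is the lemma. Start with $x_0=x$ and $C_0=4$.

Given $x_k$ with $k\le n-3$, write $q=q_k$ and $m_j=q(M,G_j)>0$. Let
$y=x_k+\sum v_jG_j$ minimize $\mathcal E_k(y)+\kappa\sum v_j^2m_j$, where
$\kappa$ is chosen below. The minimum is at most $C_k$. Differentiating in $v_j$
gives
\begin{equation}\label{EL}
q(y,G_j)=(\kappa v_j+w_j)m_j.
\end{equation}
Here $w_j$ is twice a weighted average of the $c_b(y)$, so
$|w_j|\le w:=2\sqrt{2C_k}$ by \eqref{CS}. Put $x_{k+1}=y$ and $u=u^{(k)}+v$.

\emph{The pointwise bound.} Suppose that $\bar u=\max|u_j|>R$. Changing signs if
necessary, let $\bar u=u_j$. Since $q(G_{j'},G_j)\ge0$ for $j'\ne j$ and
$\bar uA-x$ is nef,
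\[
q(y,G_j)\le q\Big(x+\bar u\sum G_{j'},G_j\Big)
=2n\bar um_j-q(\bar uQ+\bar uA-x,G_j)\le2n\bar um_j.
\]
By \eqref{EL}, $\kappa(\bar u-2^kR)\le(2n+w)\bar u$. If $\kappa\ge2(2n+w)$, this
gives $\bar u\le2^{k+1}R$.

\emph{The integral bound.} We have $M^{n-1}G_j\le m_j$ and
$\sum M^{n-1}G_j\le4n$. Hence $\sum|v_j|M^{n-1}G_j\le(4nC_k/\kappa)^{1/2}$. Fix
$\kappa=\kappa(n,\sigma,k)\ge2(2n+w)$ so that this is at most $\sigma/n$.

\emph{The energy bound.} Write $q=\Pi M$, where $\Pi=M^{n-3-k}(M+Q)^k$. Then
\[
-q_{k+1}(y,y)=-(2n+1)q(y,y)+\Pi Ay^2+\sum\Pi G_jy^2,
\]
and $-q(y,y)\le C_k$. The Hodge index theorem, \eqref{CS} and $A\le2nM$ give
\[
\Pi Ay^2\le\frac{q(A,y)^2}{q(A,M)}\le4n\|y\|_q^2\le4nC_k.
\]
The Hodge index theorem on a resolution of each $G_j$, together with
\eqref{EL}, gives
\[
\sum\Pi G_jy^2\le\sum\frac{q(y,G_j)^2}{m_j}\le2\kappa C_k+2w^2\sum m_j
\le2\kappa C_k+2^{k+3}nw^2.
\]
The numbers $c_b(y)$ with $b\le k$ are already bounded. Finally,
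$|a_{k+1}c_{k+1}(y)|=|S_kQy|\le\|Q\|_k\|y\|_k\le4\sqrt{C_k}$. So
$\mathcal E_{k+1}(y)$ is bounded in terms of $n$ and $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Scaling $M$ and $x$ together, we may assume $M^n=1$. Write $\deg=\deg_M$, and
put $\rho=\epsilon/C$, where $C$ will be large in terms of $n$ and $\epsilon$.

\emph{Step 1: separation.} The classes of the required form make up a compact
convex neighborhood of $0$. If $x$ is not in it, there is a linear form $\eta$
that is at most $\epsilon/2$ on it, with $\eta(x)>\epsilon/2$. Then
$\gamma=\deg-\eta$ satisfies
\begin{itemize}
\item[(a)] $0<\gamma(\beta)<2\deg\beta$ for nonzero pseudo-effective $\beta$;
\item[(b)] $\gamma(P)>(1-\rho)\deg P$ for nonzero movable $P$;
\item[(c)] $\gamma(M)<1+\rho$;
\item[(d)] $\deg x-\gamma(x)>\epsilon/2$.
\end{itemize}
These conditions are open in $\gamma$.

\emph{Step 2: the Minkowski problem.} Maximize the volume over the compact set
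of pseudo-effective classes with $\gamma=1$. By (V1) and (a), a maximizer is big
and movable. By (V3), a multiple $\alpha$ of it satisfies
$\langle\alpha^{n-1}\rangle=\gamma$. Add a small multiple of $M$ to $\alpha$,
and change $\gamma$ accordingly. Then (a)--(d) still hold, and the non-K\"ahler
locus of $\alpha$ contains no divisor.

By (b), (c) and the Khovanskii-Teissier inequality,
\begin{equation}\label{volalpha}
(1-\rho)\deg\alpha<\gamma(\alpha)=\vol(\alpha)\le\gamma(M)^{n/(n-1)}
<(1+\rho)^2.
\end{equation}
So $\deg\alpha<2$ for small $\rho$, and $2nM-\alpha$ is big by (V2). On a
modification $Y_0$ write $2nM-\alpha=A+[D_0]$, with $A$ K\"ahler and $D_0$ an
effective simple normal crossing divisor. Fix $R\ge1$ such that $RA\pm x$ are
nef.

\emph{Step 3: a nef approximation.} Take decompositions
$\pi^*\alpha=Q+[E]$ over $Y_0$ as in (V3). Write $\pi^*D_0+E=\sum G_j$, and let
$G'$ be the part that is exceptional over $X$. We claim that $Q^{n-1}G'\to0$.
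First, $Q^{n-1}E\to0$. If a component $D$ of $D_0$ is exceptional over $X$, then
adding it to $\alpha$ does not change the volume, so $Q^{n-1}\pi^*D\to0$. For
any other component, (V4) gives $Q^{n-1}(\pi^*D-\widetilde D)\to0$. This proves
the claim.

We can therefore choose $Q$ so that the linear form $y\mapsto Q^{n-1}y$ on
$H^{1,1}(X)$ satisfies (a)--(d), and so that
\[
2^nR\,Q^{n-1}G'<\epsilon/20,\qquad Q^n>(1-\rho)\deg\alpha.
\]
The sequence $a_b=M^{n-b}Q^b$ is log-concave, with $a_0=1$,
$|a_{n-1}-1|<\rho$ and $a_n>(1-\rho)a_1$. Its consecutive ratios decrease, and
the last is at least $(1-\rho)/(1+\rho)$ times the first. Hence $a_b=1+O(\rho)$
for all $b$, with constants depending only on $n$. It follows that
$\|Q-M\|_b^2=O(\rho)$.

\emph{Step 4: the contradiction.} Apply Lemma \ref{truncate} with
$\sigma=\epsilon/20$, and put $x'=x+\sum u_jG_j$. By \eqref{CS},
\[
|(M^{n-1}-Q^{n-1})x'|\le\sum_b\|Q-M\|_b\|x'\|_b\le C'(n,\epsilon)\sqrt\rho.
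\]
If $G_j$ is not exceptional over $X$, it is bounded above by the pullback of its
image in $X$. So (a) gives $Q^{n-1}G_j\le2M^{n-1}G_j$. Therefore
\[
\Big|(M^{n-1}-Q^{n-1})\sum u_jG_j\Big|\le3\sigma+2^nR\,Q^{n-1}G'<\epsilon/5.
\]
Now (d) gives $\epsilon/2<C'(n,\epsilon)\sqrt\rho+\epsilon/5$. This is false
once $C=\epsilon/\rho$ is large in terms of $n$ and $\epsilon$.
\end{proof}

\section{Kernel characterizations for a single class}\label{sec:single}

Throughout this section $n\ge3$, and $L$ is a nef class with
$1\le\nu=\nd(L)\le n-1$. We put $\delta=n-\nu$.

\subsection{The critical power}
Assume $\nu\ge2$. Let $Z$ be the span of the prime divisors annihilated by
$L^{\nu-1}$, and put $\ell_j(\beta)=L^j\omega^{n-1-j}\beta$. Fix a norm
$|\cdot|$ on $H^{1,1}(X)$.

\begin{lem}\label{bounded}
There is a constant $C$ such that $|P|\le C\ell_{\nu-1}(P)$ for movable $P$, and
$\dist(\beta,Z)\le C\ell_{\nu-1}(\beta)$ for pseudo-effective $\beta$.
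\end{lem}
\begin{proof}
Put $q_j=L^j\omega^{n-2-j}$. Let $\mathcal C$ be the closed cone of
pseudo-effective $\beta$ with $q_j(\beta,\beta)\ge0$ for all $j$. It contains
the movable cone. Suppose that $\beta\in\mathcal C$ and that
$\ell_{j+1}(\beta)=q_j(L,\beta)=0$ for some $j\le\nu-2$. Since $q_j(L,L)>0$, we
get $\beta\in\ker q_j$, and hence $\ell_j(\beta)=0$. By descending induction,
$\ell_{\nu-1}(\beta)=0$ forces $\beta=0$. By compactness,
$\ell_{\nu-1}\ge c|\cdot|$ on $\mathcal C$ for some $c>0$.

A limit of normalized classes of distinct prime divisors lies in $\mathcal C$,
because $q_j(D,D')\ge0$ for $D\ne D'$. So only finitely many prime divisors
violate $\ell_{\nu-1}(D)\ge c|D|/2$. Hence $|D|\le C\ell_{\nu-1}(D)$ whenever
$\ell_{\nu-1}(D)\ne0$. The second bound now follows from (V1).
\end{proof}

\begin{prop}\label{face}
Every $x\in(\ker L^{\nu-1}\cap H^{1,1}(X))+F(L)$ can be written as
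$x=P-\lambda L+D$, where $P\in F(L)$ is movable, $\lambda\ge0$ and $D\in Z$.
\end{prop}
\begin{proof}
Put $M_t=L+t\omega$, so that $M_t^n\asymp t^\delta$ as $t\to0$. Let
$\mathcal V$ be the subspace of classes $x$ for which $\|x\|_{M_t}$ stays
bounded. It contains $\ker L^{\nu-1}\cap H^{1,1}(X)$, since there
$M_t^{n-1}x=O(t^{\delta+1})$ and $M_t^{n-2}x^2=O(t^\delta)$. It contains $F(L)$,
since $\|P\|_{M_t}^2\le2$ for movable $P\le L$. Let $\mathcal K\subset\mathcal V$
be the convex cone of classes of the required form. A dense convex subset of a
finite-dimensional vector space is the whole space. So it suffices to show that
$\mathcal K$ is dense in $\mathcal V$.

Let $x\in\mathcal V$, scaled so that $\|x\|_{M_t}\le1$ for small $t$. Fix
$\epsilon>0$. Theorem \ref{approx} gives
\[
x=P_t-\lambda_tM_t+\beta_{1,t}-\beta_{2,t},
\]
with a constant $C$ independent of $t$. On pseudo-effective classes we have
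$\deg_{M_t}\ge c\,\ell_{\nu-1}$, with $c>0$ independent of $t$. By
Lemma \ref{bounded}, the $P_t$ are bounded, and
$\dist(\beta_{1,t}-\beta_{2,t},Z)\le C_0\epsilon$ with $C_0$ independent of $t$
and $\epsilon$. By (V2), $P_t\le nCM_t$. Along a subsequence,
$\lambda_t\to\lambda$ and $P_t\to P$, where $P$ is movable and $P\le nCL$. Then
$\dist(x-P+\lambda L,Z)\le C_0\epsilon$, which proves density.
\end{proof}

\subsection{The top power}
The next proof uses an iterated Cauchy-Schwarz argument, a standard device in
pluripotential theory that goes back to B{\l}ocki \cite{Blo}.

\begin{prop}\label{tangent}
$\ker L^\nu\cap H^{1,1}(X)\subset T(L)$.
\end{prop}
\begin{proof}
Let $L^\nu x=0$. It suffices to show that $L+t\omega+tx$ is big for small $t>0$,
since we can then replace $x$ by $\pm x/\epsilon$. Choose $\omega_1$ with
$\omega_1\pm x$ K\"ahler. Put
\[
M=L+t(\omega+\omega_1),\qquad y=tx,\qquad A_\pm=t(\omega+\omega_1\pm x).
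\]
Let $Q\le M$ be any nef class on a modification. Let $e_b$ be the maximum of
$|\Pi y|/M^n$ over all products $\Pi$ of $b$ factors $Q$ and $n-1-b$ factors
from $\{L,A_+,A_-\}$. Since $L^\nu x=0$ and $M^n\asymp t^\delta$, we have
$e_0=O(t)$.

Let $q$ be a product of $b$ factors $Q$ and $n-2-b$ factors from
$\{L,A_+,A_-\}$. Then $q(M,M)\le2^nM^n$ and $0\le q(Q,M)\le q(M,M)$. Since
$M=L+(A_++A_-)/2$ and $y=(A_+-A_-)/2$, we also have $|q(y,M)|\le2e_bM^n$ and
$|q(y,y)|\le e_bM^n$. By \eqref{CS},
\[
q(Q,y)^2\le4q(y,M)^2+2q(M,M)|q(y,y)|.
\]
This also holds if $q(M,M)=0$, because $M\pm y$ are nef. Thus
$e_{b+1}\le C_n(e_b+\sqrt{e_b})$. So $|Q^{n-1}y|=o(t^\delta)$, uniformly in $Q$.

Now put $\alpha_s=L+t\omega+sy$ for $0\le s\le1$, so that $\alpha_s\le M$. By
(V3), $\frac{d}{ds}\vol(\alpha_s)=o(t^\delta)$ uniformly while $\alpha_s$ is
big. Since $\vol(\alpha_0)\asymp t^\delta$, the volume stays positive on
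$[0,1]$.
\end{proof}

\section{Geometric applications}\label{sec:app}

We now assemble the preceding results.

\subsection{Proofs of the main results}

\begin{lem}\label{degreeone}
If $|I|\le n-2$, then
$K_I(X)\subset\ker\cL_I$ and $U_I(X)\cap H^{1,1}(X)\subset Z^1(\cL_I)+K_I(X)$.
\end{lem}
\begin{proof}
Put $k=|I|$, $L=L_I$, $\nu=\nd(L)$ and $q=\cL_I\omega^{n-2-k}$. If $\nu<k$, then
$\cL_I=0$ and there is nothing to prove. If $\nu\ge k+2$, apply
Proposition \ref{support} with $i=1$. Only divisors $V$ contribute, and
$U_I(\widetilde V)\cap H^{0,0}(\widetilde V)\ne0$ implies $\cL_I\cdot[V]=0$. In
the two remaining cases we use
\[
W_{k-1}(L)\cap H^{1,1}(X)\subset\ker L^k+\R L.
\]

Let $\nu=k$. Then $L\in\ker L^k$, so Proposition \ref{tangent} gives the second
inclusion. If $x\in T(L)$ and $A$ is K\"ahler, then $q(A,L)=0$ gives
$|q(A,x)|\le\epsilon\,q(A,\omega)$ for all $\epsilon>0$. So $x\in\ker q$, and
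\eqref{kerq} gives the first inclusion.

Let $\nu=k+1$. For movable $P,P'\le L$ we have $0\le q(P,P')\le q(L,L)=0$, so $q$
vanishes on $F(L)$. Thus $q(x,x)=q(x,\omega)=0$ for $x\in K_I(X)$. Either
$\cL_I=0$, or the Hodge index theorem and \eqref{kerq} give $\cL_Ix=0$. For the
second inclusion, let $x\in U_I(X)\cap H^{1,1}(X)$. By Proposition \ref{face},
$x=x'+D$ with $x'\in F(L)$ and $D\in Z$. A prime divisor annihilated by $L^k$ is
annihilated by $\cL_I$, so $D\in Z^1(\cL_I)$. Hence $\cL_Ix'=0$, and
$x'\in K_I(X)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main1}]
For $V\in\Irred^{l-1}(X)$ we have $\dim V\ge m+2$, so Lemma \ref{degreeone}
applies on $\widetilde V$. With the projection formula, it shows that the right
side lies in the kernel.

Conversely, by Proposition \ref{decouple} it suffices to treat
$U_I(X)\cap H^{l,l}(X)$. Let $V$ have codimension $c\le l-2$. By hypothesis,
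$\nd_V(L_I)\ge|I|+2(l-c)$. Proposition \ref{support} on $\widetilde V$ then shows
that $\iota_{V*}U_I(\widetilde V)\cap H^{l,l}(X)$ lies in the sum of the
analogous spaces for smaller subvarieties. Starting from $V=X$ and iterating, we
are left with subvarieties of codimension at least $l-1$.

Those of codimension greater than $l$ contribute nothing. Those of codimension
$l$ contribute elements of $Z^l(\cL)$. For those of codimension $l-1$ we apply
Lemma \ref{degreeone} on $\widetilde V$, and note that $\iota_{V*}$ maps
$Z^1(\cL_I)$ into $Z^l(\cL)$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{KT} and \ref{critical}]
Put $q=\cL$. If equality holds in Corollary \ref{KT}, then $q(B,B)>0$, and the
Hodge index theorem gives $A-cB\in\ker q$ with $c=q(A,B)/q(B,B)$. The converse
is immediate. Now apply Theorem \ref{main1}.

Let $\cL$ be critical. An element of $K_I(X)$ is a difference $P-P'$ of movable
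classes bounded by a multiple of $L_I$, and $q(L_I,L_I)=0$ if $K_I(X)\neq0$. So
$\cL PP'=0$, and $\cL\omega(P-P')=0$. Conversely, every difference as in (1)
lies in $\ker q$ by the Hodge index theorem. This proves (1).

Let $\nd(L_I)=|I|+1$. By the nonvanishing criterion \cite[Theorem B]{HX22},
$\cL_IL_I\ne0$. So $K_I(X)$ is a hyperplane of $F(L_I)$. If the ray of $L_I$ is
not extremal, then $\dim F(L_I)\ge2$ and $K_I(X)\neq0$. Suppose that it is
extremal and that $\cL$ annihilates no prime divisor. For $x\in F(L_I)$,
Proposition \ref{face} shows that $\lambda L_I\pm x$ are movable for large
$\lambda$. Hence $x\in\R L_I$, and $K_I(X)=0$. This proves (2).
\end{proof}

\subsection{Examples}

\begin{example}\label{sharp}
Let $X$ be the product of a smooth quadric fourfold and $\mathbb P^1$. Let $L$ be
the pullback of the hyperplane class of the quadric, and take $m=1$ and $l=2$.
Lefness below degree $l-2$ is an empty condition. The hypothesis of
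Theorem \ref{main} fails, because $\nd(L)=4<5$. The difference of two planes
from opposite rulings pulls back to a nonzero element of
$\ker L\cap H^{2,2}(X)$. However, $\nd_V(L)\ge3$ for all divisors, and
$\nd_V(L)\ge2$ in codimension two. So the right side in Theorem \ref{main} is
zero.
\end{example}

\begin{example}\label{tangentex}
Let $E_0$ be an elliptic curve, and put $J=\{(a,b,c)\in E_0^3:a+b+c=0\}$. Let
$\Gamma\to\Gamma_0$ be a connected \'etale $\mathfrak S_3$-cover of a curve of
genus two. Put $X=(\Gamma\times J)/\mathfrak S_3$, and let $L$ be the class of a
fiber of $X\to\Gamma_0$. By Schur's lemma,
\[
H^{1,1}(X)=\R L\oplus H'\oplus\R\theta,
\]
where $\theta$ is an invariant K\"ahler class of $J$, and $H'$ is the invariant
$(1,1)$-part of $H^1(\Gamma)\otimes H^1(J)$. The Chevalley-Weil formula gives
$H'\ne0$. We have $\ker L=\R L\oplus H'$ and $Z^1(L)=\R L$. The Hodge index
theorem for $L+\theta$ gives $h^2\theta<0$ for $0\ne h\in H'$.

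Let $(\alpha,\beta)$ be a degenerate pair in the sense of \cite{HX} on a
modification $\mu:Y\to X$. This means that $\alpha,\beta$ are nef,
$L\alpha\beta=0$, and $LA\alpha=LA\beta$ for a K\"ahler class $A$. Put
$y=\alpha-\beta$. The Hodge index theorem gives $Ly=0$, so
$L\alpha^2=L\beta^2=0$. Write $\mu_*y=aL+h$ with $h\in H'$. We show that $h=0$.

Let $b$ be the common coefficient of $\theta$ in $\mu_*\alpha$ and $\mu_*\beta$.
These classes are movable, so their squares pair nonnegatively with $\theta$. If
$b=0$, they therefore have no component in $H'$, and $h=0$.

Suppose $b\ne0$, and consider the form $q=\alpha$ on $Y$. The class $L$ is
isotropic and is not in $\ker q$. The classes $\alpha,\beta$ are orthogonal to
$L$ and have nonnegative squares. So they lie in $\R L+\ker q$, and
$\alpha y\in\R\,\alpha L$. Write $y=\mu^*\mu_*y+[E']$ with $E'$ exceptional.
Then $LE'=0$. Exceptional curves on the general fiber are negative definite, so
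$E'$ is vertical. Since $h$ restricts to zero on fibers, $E'h=Lh=0$. Hence
$0=\alpha yh=b\,h^2\theta$, and again $h=0$.

So null divisors and degenerate pairs span only $\R L$, whereas
$\ker L=T(L)=\R L\oplus H'$.
\end{example}

\end{document}
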